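\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\def\CM{{\mathcal{M}}}
\def\CN{{\mathcal{N}}}
\def\bF{{\mathbb F}}
\def\HHH{\operatorname{H}\nolimits}
\def\Hom{\operatorname{Hom}\nolimits}
\def\cx{\operatorname{cx}\nolimits}
\def\rank{\operatorname{rank}\nolimits}
\def\Db{\operatorname{{\bf D}}^b}

\title[The homology of perfect complexes]
{Exponential lower bounds for the homology of complexes of projective modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{20C20 (primary), 20J06, 18G80, 57S17}

\begin{document}

\begin{abstract}
Let $k$ be a field of characteristic $p>0$ and let $H$ be a finite group scheme
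whose cohomology ring has Krull dimension $d$. Suppose that the homology of a
bounded complex of finitely generated projective $kH$-modules is nonzero and has
only trivial composition factors. We show that it has dimension at least
$p^{d/(p-1)}$. For complexes of arbitrary modules the same holds with $d$ replaced
by the codimension of the support variety. So Carlsson's conjecture is true at
every prime if its base $2$ is replaced by $p^{1/(p-1)}$, and the rank of an
elementary abelian $p$-group acting freely on a product of $n$ spheres is bounded
linearly in $n$. In characteristic $2$ the bound is attained for every $H$.
\end{abstract}

\maketitle

\section{Introduction}
Let $H$ be a finite group scheme over a field $k$ of characteristic $p>0$, and let
$C$ be a cyclic group of order $p$. In \cite{Cneg}, Carlson studies the thick
tensor ideal $\CM$ of $k(H\times C)$-modules that are supported at the point
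determined by $C$. His tool is a construction that turns a complex of $kH$-modules
into a $k(H\times C)$-module, on which the nonprojective Jordan blocks of $C$
count the homology of the complex. A projective resolution of $k$ yields the
idempotent module of $\CM$. It has a single such block, but in general it has
infinite dimension. A bounded complex of projective modules yields an object of
$\CM$ itself, and one may ask how few blocks that object can have. In other words,
how small can the homology of a bounded complex of projective modules be?

This is an old problem. For an elementary abelian $p$-group of rank $r$, Carlsson
\cite{Cs2} conjectured that nonzero homology has total dimension at least $2^r$.
The motivating case is the chain complex of a finite CW-complex with a free
action. There the conjecture would imply that a free action on a product of $n$
spheres forces $r\leq n$. For $p=2$ the conjecture was settled recently by
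VandeBogert \cite{V}. For $p$ odd and $r\geq 8$, Iyengar and Walker \cite{IW}
showed that its algebraic form is false (see also \cite{Cranks}), and this left
open the order of growth. To our knowledge, the general lower bounds at an odd
prime have been linear in $r$, both for complexes and for spaces
\cite{AP, ABIM}. For products of spheres, the inequality $r\leq n$ is known under
extra hypotheses, such as when the spheres have equal dimensions \cite{Cs1, AB} or
when $p$ is large compared to the dimensions \cite{Ha}.

We prove that the growth is exponential at every prime, and not only for groups.
Let $d$ be the Krull dimension of $\HHH^*(H,k)$. Let $X$ be a bounded complex of
finitely generated $kH$-modules whose support variety has dimension $c$, so that
$c=0$ if the modules are projective. Assume that the homology of $X$ is nonzero
and has only trivial composition factors. The main result,
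Theorem~\ref{thm:main}, is that
\[
\sum_j \dim \HHH^j(X) \ \geq \ p^{(d-c)/(p-1)}.
\]
The condition on composition factors is automatic for unipotent group schemes. It
can be omitted for finite groups, but not in general. It follows that a free
action of an elementary abelian $p$-group of rank $r$ on a product of $n$ spheres
of any dimensions has $r\leq n(p-1)/\log_2p$. For $p=2$ the bound in the theorem
is attained for every $H$ and every $c$, so it extends VandeBogert's theorem to
all finite group schemes. For $p$ odd we do not determine the best base of the
exponential, and we do not decide whether $2^r$ holds for actions on spaces.

The proof takes place over the products $H\times C^n$, with $C^n$ permuting the
factors of the $p^n$-th tensor power of $X$. We measure that tensor power by a
rank defined on a Verdier localization of the derived category. Suppose that
$c=0$ and that the homology has dimension $h$. Then passing from $n-1$ to $n$
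multiplies the rank by at most $h^{p-1}$. On the other hand, a count of degrees
shows that the rank grows at least like $p^{nd}$. The idea of playing the size of
a tensor power against an operation that behaves like Frobenius comes from the
work of Walker \cite{W} and VandeBogert and Walker \cite{VW} on the total rank
conjecture, and from \cite{V}. We also use the norm map of Evens \cite{E} and the
complexes that Benson and Carlson \cite{BC} attach to a system of parameters.


\section{Preliminaries} \label{sec:prelim}
Throughout, $k$ is a field of characteristic $p>0$. Let $G$ be a finite group
scheme over $k$. Its group algebra $kG$ is a finite dimensional cocommutative Hopf
algebra, and its projective modules are the same as its injective modules. A
\emph{complex} is a bounded cochain complex of finitely generated $kG$-modules,
and $\Db(kG)$ is the derived category of these. Tensor products are over $k$, with
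the diagonal action. For a complex $X$, put
\[
h(X)=\sum_j\dim\HHH^j(X), \qquad
\HHH^j(G,X)=\Hom_{\Db(kG)}(k,X[j]),
\]
and let $P_G(X,t)=\sum_j\dim\HHH^j(G,X)\,t^j$. We rely on the following theorem.

\begin{thm} \cite{FS} \label{thm:fs}
The algebra $\HHH^*(G,k)$ is finitely generated. For any complexes $X$ and $Y$,
$\Hom^*(Y,X)=\bigoplus_j\Hom_{\Db(kG)}(Y,X[j])$ is a finitely generated module
over it.
\end{thm}

In particular, $P_G(X,t)$ converges for $0<t<1$, and we regard it as a real
valued function on that interval. The support variety $V_G(X)$ is the union of the
supports of the modules $\Hom^*(S,X)$, for $S$ simple, in the spectrum of the even
part of $\HHH^*(G,k)$. Its dimension is the \emph{complexity} $\cx_G(X)$, which is
the polynomial rate of growth of a minimal injective resolution of $X$. A complex
is \emph{perfect} if it is isomorphic in $\Db(kG)$ to a bounded complex of
projective modules. This happens exactly when $V_G(X)$ is contained in the origin.
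The tensor product of a perfect complex with any complex is perfect.

We say that $X$ is \emph{built from $m$ copies of $Y$} if there are triangles
\[
X_{i-1}\longrightarrow X_i\longrightarrow Y[s_i]\longrightarrow X_{i-1}[1],
\qquad 1\leq i\leq m,
\]
with $X_0=0$ and $X_m\cong X$. By the octahedral axiom, the numbers of copies add
in a triangle. Call $X$ \emph{unipotent} if all composition factors of its
homology are trivial. Truncation shows that a unipotent complex $X$ is built from
$h(X)$ copies of $k$. Cones and tensor products of unipotent complexes are
unipotent.

For $\xi\in\HHH^b(G,k)$ with $b>0$ even, define $K(\xi)$ by the triangle
\[
K(\xi)\longrightarrow k\xrightarrow{\ \xi\ }k[b]\longrightarrow K(\xi)[1].
\]
For a sequence $\xi=(\xi_1,\dots,\xi_s)$ of such classes, of degrees
$b_1,\dots,b_s$, let $K(\xi)=K(\xi_1)\otimes\dots\otimes K(\xi_s)$, and write
$\xi^m$ for the sequence of $m$-th powers. The empty sequence gives $K(\xi)=k$.
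These are essentially the complexes of \cite{BC}.

\begin{lemma} \label{lem:koszul}
Let $\xi$ be a sequence as above and let $X$ be a complex.
\begin{enumerate}
\item $K(\xi)$ is unipotent and $h(K(\xi))=2^s$.
\item $K(\xi^m)$ is built from $m^s$ copies of $K(\xi)$.
\item $V_G(X\otimes K(\xi))$ is contained in the set of points of $V_G(X)$ at
which all the $\xi_i$ vanish.
\item For $0<t<1$,
\[
P_G(X\otimes K(\xi),t)\ \geq\ P_G(X,t)\prod_{i=1}^s(1-t^{b_i}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on $s$, it is enough to treat a single class $\xi$ of degree $b$.
Item (1) holds because $\xi$ induces zero on homology. Item (2) follows from the
triangles $K(\xi^{m-1})\to K(\xi^m)\to K(\xi)[b(m-1)]$ supplied by the octahedral
axiom. For $S$ simple, $\Hom^*(S,X\otimes K(\xi))$ is an extension of shifts of
the kernel and the cokernel of $\xi$ on $\Hom^*(S,X)$. This gives (3). Finally,
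the exact sequence
\[
\HHH^{j-1}(G,X)\longrightarrow\HHH^{j-1+b}(G,X)\longrightarrow
\HHH^{j}(G,X\otimes K(\xi))
\]
shows that $P_G(X\otimes K(\xi),t)\geq (t^{1-b}-t)P_G(X,t)$, and
$t^{1-b}-t=t^{1-b}(1-t^b)\geq 1-t^b$.
\end{proof}

The next lemma is a form of a well known nilpotence argument.

\begin{lemma} \label{lem:build}
Suppose that $X$ is unipotent with $h(X)\neq0$, and that $K$ is unipotent and
perfect. Then $K$ is a direct summand of a complex that is built from finitely
many copies of $X$.
\end{lemma}

\begin{proof}
Shift $X$ so that its lowest nonzero homology is $\HHH^0(X)$. This module contains
a copy of $k$, so there is a map $k\to X$ in $\Db(kG)$ that is injective on
homology. Complete it to a triangle $I\xrightarrow{\varphi}k\to X\to I[1]$. Then
$I$ is unipotent, with homology in degrees at least $1$. Hence $I^{\otimes m}$ has
homology in degrees at least $m$. We may take $K$ to be a bounded complex of
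injective modules, so there are no nonzero maps $I^{\otimes m}\otimes K\to K$ when
$m$ is large. For such $m$, $K$ is a direct summand of $Q\otimes K$, where $Q$ is
the cone of $\varphi^{\otimes m}:I^{\otimes m}\to k$.

By the octahedral axiom, $Q$ is an iterated extension of the complexes
$I^{\otimes j}\otimes X$ for $0\leq j<m$. Each $I^{\otimes j}\otimes K$ is
unipotent and hence is built from copies of $k$. So $Q\otimes K$ is built from
copies of $X$.
\end{proof}


\section{Ranks in a localized category} \label{sec:rank}
Now fix a finite group scheme $H$ over $k$. Let $C$ be a cyclic group of order
$p$, and for $n\geq0$ set
\[
F_n=C^n,\qquad G_n=H\times F_n .
\]
Thus $G_0=H$ and $G_n=G_{n-1}\times C$. Let $S_n\subseteq\HHH^*(F_n,k)$ be the
subalgebra generated by the Bocksteins of the elements of $\HHH^1(F_n,\bF_p)$. It
is a polynomial ring on $n$ generators of degree $2$, and $\HHH^*(F_n,k)$ is a
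finitely generated module over it. By inflation, $S_n$ acts on $\HHH^*(G_n,X)$ for
any complex $X$ of $kG_n$-modules. Define
\[
\rho(X)\ =\ 2^{-n}\,\rank_{S_n}\HHH^*(G_n,X)\ \in\ [0,\infty],
\]
where the rank is the dimension after extending scalars to the field of fractions
of $S_n$. When $n=0$ this is the total dimension of $\HHH^*(H,X)$.

Let $\CN$ be the thick subcategory of $\Db(kG_n)$ generated by the complexes that
are induced from $H\times F'$ for proper subgroups $F'$ of $F_n$. It is a tensor
ideal, since the tensor product of an induced complex with any complex is induced.
We call its objects \emph{negligible}. The first lemma implies that $\rho$ depends
only on the isomorphism class of an object in the Verdier localization
$\Db(kG_n)/\CN$.

\begin{lemma} \label{lem:rank1}
The function $\rho$ has the following properties.
\begin{enumerate}
\item It is invariant under shifts and additive on direct sums. For a triangle
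$Y\to X\to W\to Y[1]$, we have $\rho(X)\leq\rho(Y)+\rho(W)$.
\item It vanishes on negligible complexes.
\item If a map $Y\to X$ has negligible cone, then
$\rho(Z\otimes Y)=\rho(Z\otimes X)$ for every complex $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The long exact sequence in cohomology is $S_n$-linear, and extension to the field
of fractions is exact. This proves (1). If $X$ is induced from $H\times F'$, then
by the Eckmann--Shapiro lemma $S_n$ acts on $\HHH^*(G_n,X)$ through its
restriction to $F'$. That restriction has a nonzero kernel when $F'\neq F_n$, so
$\rho(X)=0$. Now (2) follows from (1). Item (3) follows from (1) and (2), because
$\CN$ is a tensor ideal.
\end{proof}

\begin{lemma} \label{lem:rank2}
Suppose that $X$ is a complex of $kG_n$-modules whose restriction to $H$ is
perfect. Then $\rho(X)$ is finite, and
\[
\rho(X)\ =\ \lim_{t\to1^-}(1-t)^nP_{G_n}(X,t).
\]
If $n\geq1$, then $\rho(X)\leq\rho(X_{\downarrow G_{n-1}})$, where the right side
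is computed over $G_{n-1}$.
\end{lemma}

\begin{proof}
The hypothesis implies that $\HHH^*(H,X)$ has finite total dimension. So the $E_2$
page of the spectral sequence
\[
\HHH^i(F_n,\HHH^j(H,X))\ \Rightarrow\ \HHH^{i+j}(G_n,X)
\]
has finitely many nonzero rows and is finitely generated over $S_n$. Hence
$\HHH^*(G_n,X)$ is finitely generated over $S_n$. A finite graded free resolution
of this module shows that $P_{G_n}(X,t)=f(t)/(1-t^2)^n$, where $f$ is a Laurent
polynomial and $f(1)$ is the rank. The formula for $\rho(X)$ follows.

For the last statement, use the spectral sequence
\[
\HHH^i(C,\HHH^j(G_{n-1},X))\ \Rightarrow\ \HHH^{i+j}(G_n,X).
\]
The periodic resolution for $C$ shows that $\dim\HHH^i(C,V)\leq\dim V$ for any
$kC$-module $V$. Consequently $(1-t)P_{G_n}(X,t)\leq P_{G_{n-1}}(X,t)$. Multiply
by $(1-t)^{n-1}$ and take the limit.
\end{proof}


\section{Tensor induction} \label{sec:tensor}
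Write $F=F_n$ and $N=p^n$. For a complex $X$ of $kH$-modules, let $T_n(X)$ be the
tensor product of $N$ copies of $X$ indexed by the elements of $F$. Let $H$ act
diagonally, and let $F$ permute the factors by translation, with the usual signs.
The two actions commute because $kH$ is cocommutative. So $T_n(X)$ is a complex of
$kG_n$-modules, and $T_0(X)=X$.

By the K\"unneth theorem, $T_n$ preserves quasi-isomorphisms. Hence the
isomorphism class of $T_n(X)$ in $\Db(kG_n)$ depends only on that of $X$ in
$\Db(kH)$. Rearranging factors gives natural isomorphisms
\begin{equation} \label{eq:T}
T_n(X\otimes Y)\cong T_n(X)\otimes T_n(Y),\qquad
T_n(X)_{\downarrow G_{n-1}}\cong T_{n-1}(X)^{\otimes p}.
\end{equation}
Also $T_n(k[s])\cong k[Ns]$, since a $p$-group acts trivially on a one dimensional
space over $k$. The functor $T_n$ is not exact, but its failure to be exact is
negligible.

\begin{lemma} \label{lem:exact}
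Let $0\to Y\to X\to W\to0$ be an exact sequence of complexes of $kH$-modules, and
let $Y'$ be the kernel of the surjection $T_n(X)\to T_n(W)$. Then
$T_n(Y)\subseteq Y'$, and $Y'/T_n(Y)$ is negligible.
\end{lemma}

\begin{proof}
Let $X_j$ be the subcomplex of $T_n(X)$ spanned by the tensors that have at least
$j$ factors in $Y$. It is stable under $G_n$. We have $X_1=Y'$ and $X_N=T_n(Y)$,
and
\[
X_j/X_{j+1}\ \cong\ \bigoplus_{U\subseteq F,\ |U|=j}
Y^{\otimes U}\otimes W^{\otimes(F\setminus U)} .
\]
The group $F$ permutes these summands as it permutes the subsets $U$. The sum over
an orbit is induced from $H\times F'$, where $F'$ is the stabilizer of a subset in
the orbit. If $0<j<N$, then $F'\neq F$.
\end{proof}

For a complex $X$ of $kH$-modules, put $\rho_n(X)=\rho(T_n(X))$.

\begin{prop} \label{prop:count}
Suppose that $X$ is built from $m$ copies of $Y$ in $\Db(kH)$. Then for every
complex $Z$ of $kG_n$-modules,
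\[
\rho(Z\otimes T_n(X))\ \leq\ m\,\rho(Z\otimes T_n(Y)).
\]
In particular, the following hold.
\begin{enumerate}
\item If $X$ is unipotent, then $\rho(Z\otimes T_n(X))\leq h(X)\rho(Z)$.
\item If $X'$ is a direct summand of $X$ in $\Db(kH)$, then
$\rho_n(X')\leq m\,\rho_n(Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Every triangle in $\Db(kH)$ is isomorphic to one that comes from an exact sequence
of complexes. So Lemmas \ref{lem:exact} and \ref{lem:rank1} show that the function
$X\mapsto\rho(Z\otimes T_n(X))$ is subadditive on triangles. It is invariant under
shifts because $T_n(X[s])\cong T_n(X)[Ns]$. This proves the inequality. For (1),
take $Y=k$. For (2), take $Z=k$ and note that $T_n(X')$ is a direct summand of
$T_n(X'\oplus X'')$ for any $X''$.
\end{proof}

Next we apply $T_n$ to cohomology classes. Let $\zeta\in\HHH^a(H,k)$ be nonzero,
with $a>0$ even. Let $R$ be the truncated projective resolution
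\[
0\longrightarrow\Omega^a(k)\longrightarrow P_{a-1}\longrightarrow\dots
\longrightarrow P_0\longrightarrow 0,
\]
with $P_0$ in degree $0$. The augmentation $\varepsilon:R\to k$ is a
quasi-isomorphism. The class $\zeta$ is represented by a chain map
$\hat\zeta:R\to k[a]$, which is surjective because $\zeta\neq0$. The \emph{norm}
of $\zeta$ is
\[
\nu_n(\zeta)\ =\ T_n(\hat\zeta)\circ T_n(\varepsilon)^{-1}\ \in\
\HHH^{Na}(G_n,k).
\]
For finite groups this is the construction of \cite{E}. We make one choice of $R$
and $\hat\zeta$ and use it for all $n$. For a sequence $\zeta$ of such classes,
$\nu_n(\zeta)$ is the sequence of their norms.

\begin{lemma} \label{lem:norm}
Let $\zeta$ be a sequence of nonzero classes of positive even degrees in
$\HHH^*(H,k)$.
\begin{enumerate}
\item For $n\geq1$, the restriction of $\nu_n(\zeta)$ to $G_{n-1}$ is
$\nu_{n-1}(\zeta)^p$. Its restriction to $H$ is $\zeta^{N}$.
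\item There is a map $T_n(K(\zeta))\to K(\nu_n(\zeta))$ whose cone is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
The tensor product of maps between shifts of $k$ is their cup product. So (1)
follows from the second isomorphism in \eqref{eq:T} and the equality
$\nu_0(\zeta)=\zeta$.

For a single class, $K(\zeta)$ is isomorphic to the kernel of $\hat\zeta$, and
$K(\nu_n(\zeta))$ is isomorphic to the kernel of $T_n(\hat\zeta)$. So (2) is
Lemma \ref{lem:exact} in this case. For a sequence, take the tensor product of the
maps for its terms. Its cone is negligible because $\CN$ is a thick tensor ideal.
\end{proof}


\section{Two estimates} \label{sec:estimates}
We continue with the same notation, and let $d$ be the Krull dimension of
$\HHH^*(H,k)$. In this section we bound the growth of the sequence $\rho_n$ from
above and from below. The upper bound involves the homology of the complex, and
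the lower bound involves only $d$.

Let $X$ be a complex of $kH$-modules with $h(X)\neq0$ and complexity $c$. By
Noether normalization, there is a sequence $\theta=(\theta_1,\dots,\theta_c)$ of
nonzero classes of positive even degrees in $\HHH^*(H,k)$ whose only common zero
on $V_H(X)$ is the origin. By Lemma \ref{lem:koszul}(3), $X\otimes K(\theta^m)$ is
perfect for every $m\geq1$.

\begin{prop} \label{prop:upper}
Suppose that $X$ is unipotent, and let $\theta$ be as above. Then
$\rho_0(X\otimes K(\theta))$ is finite, and for all $n$,
\[
\rho_n(X\otimes K(\theta))\ \leq\
\bigl(p^c\,h(X)^{p-1}\bigr)^n\,\rho_0(X\otimes K(\theta)).
\]
\end{prop}

\begin{proof}
Let $W_n=T_n(X)\otimes K(\nu_n(\theta))$. By \eqref{eq:T} and Lemmas
\ref{lem:norm}(2) and \ref{lem:rank1}(3),
\[
\rho_n(X\otimes K(\theta))=\rho(W_n).
\]
The restriction of $W_n$ to $H$ is $X^{\otimes p^n}\otimes K(\theta^{p^n})$, which
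is perfect. So Lemma \ref{lem:rank2} applies to $W_n$. In particular, $\rho(W_0)$
is finite.

Suppose that $n\geq1$. By \eqref{eq:T} and Lemma \ref{lem:norm}(1), the
restriction of $W_n$ to $G_{n-1}$ is
\[
T_{n-1}(X)^{\otimes p}\otimes K(\nu_{n-1}(\theta)^p).
\]
By Lemma \ref{lem:koszul}(2), this complex is built from $p^c$ copies of
$W_{n-1}\otimes T_{n-1}(X)^{\otimes(p-1)}$. Hence Lemmas \ref{lem:rank2} and
\ref{lem:rank1}(1) give the first inequality in
\[
\rho(W_n)\ \leq\ p^c\,\rho\bigl(W_{n-1}\otimes T_{n-1}(X)^{\otimes(p-1)}\bigr)
\ \leq\ p^c\,h(X)^{p-1}\rho(W_{n-1}).
\]
The second comes from $p-1$ applications of Proposition \ref{prop:count}(1). The
result follows by induction on $n$.
\end{proof}

\begin{prop} \label{prop:lower}
Suppose that $Y$ is a unipotent complex of $kH$-modules with $h(Y)\neq0$. There is
a positive integer $m$ such that $\rho_n(Y)\geq p^{nd}/m$ for all $n$.
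\end{prop}

\begin{proof}
Let $\zeta=(\zeta_1,\dots,\zeta_d)$ be a homogeneous system of parameters for
$\HHH^*(H,k)$, with even degrees $a_1,\dots,a_d$. Then $K(\zeta)$ is unipotent and
perfect by Lemma \ref{lem:koszul}. By Lemma \ref{lem:build}, it is a direct
summand of a complex built from $m$ copies of $Y$, for some $m$. So
$\rho_n(K(\zeta))\leq m\,\rho_n(Y)$ for all $n$, by Proposition
\ref{prop:count}(2). It remains to show that $\rho_n(K(\zeta))\geq p^{nd}$.

The ring $\HHH^*(H,k)$ is a finitely generated module of positive rank over the
polynomial ring $k[\zeta_1,\dots,\zeta_d]$. Therefore
\[
P_H(k,t)=\frac{f(t)}{\prod_{i=1}^d(1-t^{a_i})},
\]
where $f$ is a polynomial and $f(1)\geq1$ is that rank. By the K\"unneth theorem,
$(1-t)^nP_{G_n}(k,t)=P_H(k,t)$. The class $\nu_n(\zeta_i)$ has degree $p^na_i$.
So Lemma \ref{lem:koszul}(4), applied to $G_n$, gives
\[
(1-t)^nP_{G_n}(K(\nu_n(\zeta)),t)\ \geq\
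f(t)\prod_{i=1}^d\frac{1-t^{p^na_i}}{1-t^{a_i}} .
\]
The restriction of $K(\nu_n(\zeta))$ to $H$ is the perfect complex
$K(\zeta^{p^n})$. Let $t$ tend to $1$. By Lemma \ref{lem:rank2}, the left side
tends to $\rho(K(\nu_n(\zeta)))$, and this equals $\rho_n(K(\zeta))$ by Lemma
\ref{lem:norm}(2). The right side tends to $f(1)p^{nd}$.
\end{proof}


\section{The size of the homology} \label{sec:main}
Comparing the two estimates proves the main theorem.

\begin{thm} \label{thm:main}
Let $H$ be a finite group scheme over a field $k$ of characteristic $p>0$, and let
$d$ be the Krull dimension of $\HHH^*(H,k)$. Let $X$ be a bounded complex of
finitely generated $kH$-modules of complexity $c$. Suppose that the homology of
$X$ is nonzero and that all of its composition factors are trivial. Then
\[
h(X)\ \geq\ p^{(d-c)/(p-1)}.
\]
In particular, $h(X)\geq p^{d/(p-1)}$ if $X$ is a complex of projective modules.
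\end{thm}

\begin{proof}
Choose $\theta$ as in Section \ref{sec:estimates}, and let $Y=X\otimes K(\theta)$.
Then $Y$ is unipotent and $h(Y)=2^ch(X)\neq0$. By Propositions \ref{prop:lower}
and \ref{prop:upper}, there is an $m$ such that for all $n$,
\[
p^{nd}\ \leq\ m\,\rho_n(Y)\ \leq\ m\,\rho_0(Y)\bigl(p^c\,h(X)^{p-1}\bigr)^n .
\]
The number $m\rho_0(Y)$ is finite and does not depend on $n$. Taking $n$-th roots
and letting $n$ tend to infinity, we get $p^d\leq p^c\,h(X)^{p-1}$.
\end{proof}

We finish with some consequences, a discussion of sharpness, and two remarks. For
finite groups the condition on composition factors is not needed.

\begin{cor} \label{cor:groups}
Let $G$ be a finite group of $p$-rank $r$.
\begin{enumerate}
\item If $X$ is a complex of $kG$-modules with nonzero homology and complexity
$c$, then $h(X)\geq p^{(r-c)/(p-1)}$.
\item If $B$ is a nonempty finite $G$-CW-complex whose isotropy groups have
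$p$-rank at most $s$, then
\[
\sum_j\dim\HHH^j(B;\bF_p)\ \geq\ p^{(r-s)/(p-1)}.
\]
\item If, in addition, $B$ has the mod $p$ cohomology of a product of $n$ spheres,
then
\[
r-s\ \leq\ \frac{p-1}{\log_2p}\,n .
\]
\end{enumerate}
\end{cor}

\begin{proof}
Let $E$ be an elementary abelian $p$-subgroup of rank $r$. The ring $\HHH^*(E,k)$
has Krull dimension $r$, and every complex of $kE$-modules is unipotent.
Restriction does not increase complexity, because it takes injective resolutions
to injective resolutions. So (1) is Theorem \ref{thm:main} for $E$.

The terms of the cellular cochain complex of $B$ are, as $\bF_pE$-modules, sums of
permutation modules $\bF_p[E/E']$ with $E'$ of rank at most $s$. Each of these has
complexity at most $s$, and hence so does the complex. This proves (2). In (3) the
left side of the inequality in (2) is $2^n$.
\end{proof}

For example, suppose that $p=3$ and the action is free. Then the total dimension
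of the cohomology is at least $3^{r/2}$, and for a product of $n$ spheres we get
$r<1.27\,n$. This gives the conjectured inequality $r\leq n$ for products of at
most three spheres.

\begin{prop} \label{prop:sharp}
Let $H$ and $d$ be as in Theorem \ref{thm:main}, and let $0\leq c\leq d$. Let
$\mu$ be the least nonzero value of $h(X)$ among the unipotent complexes of
complexity at most $c$. Then
\[
p^{(d-c)/(p-1)}\ \leq\ \mu\ \leq\ 2^{d-c}.
\]
In particular, $\mu=2^{d-c}$ if $p=2$.
\end{prop}

\begin{proof}
The first inequality is the theorem. For the second, take
$X=K(\zeta_1,\dots,\zeta_{d-c})$, where $\zeta_1,\dots,\zeta_d$ is a system of
parameters of even degrees, and apply Lemma \ref{lem:koszul}.
\end{proof}

For $p$ odd, outer tensor powers of the complexes in \cite{IW} show that the base
$2$ in the upper bound can be lowered for elementary abelian groups of large rank.
So for perfect complexes over these groups the best base lies in the interval
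$[\,p^{1/(p-1)},2)$. We do not know its value.

We can now answer the question raised at the start. Let $X_*$ be a chain complex
of $kH$-modules in nonnegative degrees. The \emph{resolution module} of
\cite[Section 3]{Cneg} is
\[
M(X_*)=X_0\oplus X_1^{p-1}\oplus X_2\oplus X_3^{p-1}\oplus\cdots .
\]
If $z$ generates $C$, then $z-1$ acts by moving each copy of an odd degree term to
the next copy. It sends the last copy to the term below by the boundary map, and
it sends an even degree term by the boundary map to the first copy of the term
below. Suppose that $X_*$ is a bounded complex of finitely generated projective
modules. Then $M(X_*)$ is filtered by outer tensor products of projective
$kH$-modules with $kC$-modules, so it lies in the ideal $\CM$ of the introduction.

\begin{prop} \label{prop:resol}
Suppose that $H$ is unipotent and that $X_*$ is a bounded complex of finitely
generated projective $kH$-modules with nonzero homology. Then the restriction of
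$M(X_*)$ to $C$ has at least $p^{d/(p-1)}$ nonprojective indecomposable summands.
\end{prop}

\begin{proof}
The restriction depends only on the underlying complex of vector spaces. That
complex is a direct sum of $h(X_*)$ shifts of $k$ and some shifts of
$k\xrightarrow{\cong}k$. A summand of the second kind contributes a free
$kC$-module. A summand of the first kind contributes one Jordan block, of size $1$
or $p-1$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{rem} \label{rem:steinberg}
The condition on composition factors cannot be removed from Theorem
\ref{thm:main}. Let $p=2$ and let $H$ be the first Frobenius kernel of
$\mathrm{SL}_3$. The Steinberg module is projective of dimension $8$
\cite[II.10]{J}. By \cite{SFB}, $d$ is the dimension of the variety of matrices
$x\in\mathfrak{sl}_3$ with $x^2=0$. So $d=4$, and $8<2^4$. The step that uses the
condition in an essential way is Proposition \ref{prop:count}(1).
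\end{rem}

\begin{rem} \label{rem:smith}
For free actions on spaces there is a short geometric version of the argument,
which shows where the number $p^r$ comes from. Suppose that an elementary abelian
$p$-group $E$ of rank $r$ acts freely and simplicially on a nonempty finite
simplicial complex $B$. Write $b(-)$ for the total dimension of mod $p$
cohomology. Let $D=B^p/E$, with $E$ acting diagonally, and let $C$ act on $D$ by
permuting the coordinates cyclically. The fixed points are the classes of the
points $(x,ex,\dots,e^{p-1}x)$ with $x\in B$ and $e\in E$. So the fixed set is a
disjoint union of $p^r$ copies of $B/E$, and Smith theory gives
$p^r\,b(B/E)\leq b(D)$. On the other hand, projection to the first coordinate
makes $D$ a bundle over $B/E$ with fiber $B^{p-1}$. The local systems given by the
cohomology of the fiber come from $\bF_pE$-modules, so they are filtered by
constant ones. Hence $b(D)\leq b(B)^{p-1}\,b(B/E)$ by the Serre spectral sequence,
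and $p^r\leq b(B)^{p-1}$. For a general group scheme there are no such fixed
components to count, and Proposition \ref{prop:lower} takes their place.
\end{rem}

\end{document}
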